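\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\eps}{\varepsilon}

\title{An Elementary Bound for Restricted\\
$3$-Arithmetic Progressions in $\mathbb{F}_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime, and call a progression $x,x+d,x+2d$ in $\F^n$ restricted if
$d\in\{0,1,2\}^n\setminus\{0\}$. Bhangale, Khot and Minzer used their inverse
theorem for $3$-wise correlations to prove that a set with no restricted
progression has density $O_p((\log\log\log n)^{-c_p})$. We give a short proof
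from first principles, using only Cauchy--Schwarz, Parseval, Chebyshev and the
pigeonhole principle. It yields the stronger bound $2(\log_p n)^{-1/12}$.
\end{abstract}

\section{Introduction}

Roth~\cite{Roth} proved that a subset of $\{1,\ldots,N\}$ with no three-term
arithmetic progression has density $O(1/\log\log N)$. Szemer\'edi~\cite{Sze}
showed that the density tends to zero for progressions of every fixed length,
and for length three Kelley and Meka~\cite{KM} reached a bound of the form
$\exp(-(\log N)^c)$. In $\F^n$, for a fixed odd prime $p$, Meshulam~\cite{Mes}
obtained the bound $O(1/n)$ by Roth's Fourier-analytic method. Ellenberg and
Gijswijt~\cite{EG}, building on Croot, Lev and Pach~\cite{CLP}, replaced this
by a bound that is exponentially small in $n$.

Much less is known if the common difference has to lie in $S^n$ for a small set
$S\subseteq\F$ containing $0$. Questions of this kind were raised by
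H\k{a}z{\l}a, Holenstein and Mossel~\cite{HHM} and by Green~\cite{Green}. The
density Hales--Jewett theorem~\cite{FK,Poly} applies, but with a bound of
inverse tower type. For $S=\{0,1,2\}$, Bhangale, Khot and Minzer~\cite{BKM}
proved the bound $C_p/(\log\log\log n)^{c_p}$, and together with
Liu~\cite{CSP6} they extended it to $S=\{0,1\}$. Each of these proofs rests on
a difficult inverse theorem for $3$-wise correlations over general product
spaces, established in~\cite{CSP4} and~\cite{CSP6} respectively. The same theory
underlies the counting lemma of~\cite{Count}. Conlon, Fox and Pham~\cite{CFP}
recently gave a short slice rank proof of an exponential bound when
$|S|>(p+1)/2$. For $S=\{0,1,2\}$, their condition holds only for $p=3$.

The purpose of this paper is to prove the theorem of~\cite{BKM} without that
theory, by an argument not much longer than Meshulam's.

\subsection{Main Result}

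A \emph{restricted $3$-AP} is a triple $x,x+d,x+2d$ with $x\in\F^n$ and
$d\in\{0,1,2\}^n\subseteq\F^n$ non-zero. We call $A\subseteq\F^n$ \emph{free} if
it contains no restricted $3$-AP, and write $\mu(A)=|A|/p^n$.

\begin{thm}\label{thm:main}
Let $p$ be a prime and $n\geq 2$. Every free set $A\subseteq\F^n$ satisfies
\[
\mu(A)\leq\frac{2}{(\log_p n)^{1/12}}.
\]
\end{thm}

\begin{remark}\leavevmode
\begin{enumerate}
\item Since $\log\log\log n\leq\log n$, this contains \cite[Theorem 1.1]{BKM},
with $c_p=1/12$ and $C_p=2(\log p)^{1/12}$. To our knowledge, the triple
logarithm was the best bound available for $p\geq5$. We have not optimized the
exponent.
\item The proof does not recover the result of~\cite{CSP6} for differences in
$\{0,1\}^n$. Remark~\ref{rem:binary} shows which step fails.
\end{enumerate}
\end{remark}

\subsection{Our Techniques}

We keep the outline of~\cite{BKM}: find a character that correlates with the set
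after a random restriction, then move to a subspace on which that character is
constant and which is spanned by disjointly supported $0/1$ vectors. Three
observations make this outline short to carry out.

\paragraph{Splitting the difference.}
We may count progressions with any distribution on $\{0,1,2\}^n$, and we take
$d=a+b$ with $a,b\in\{0,1\}^n$ independent and uniform. After a translation, the
progression reads
\[
x-a,\qquad x+b,\qquad x+a+2b.
\]
The first point does not involve $b$, and the second does not involve $a$. Hence
the usual two applications of Cauchy--Schwarz, as in Gowers's work~\cite{Gow},
bound the count by a box norm along the cubes $\{0,1\}^n$ and $\{0,2\}^n$.

\paragraph{Replacing cubes by subspaces.}
A box norm is monotone in the absolute values of the Fourier coefficients of the
sets along which it is taken. This lets us replace each cube by a random
coordinate subspace, through the familiar comparison of a product random walk
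with the noise operator (see~\cite{OD} for background). Intersecting the two
subspaces leaves the ordinary $U^2$ norm of a random restriction.

These two steps give Lemma~\ref{lem:control}, which is the new part of the
argument and takes the place of the inverse theorem. Its closest relative that
we know of is the control of $3$-wise correlations by the swap norm
in~\cite{CSP6}. That norm is also an average of box norms, but it needs an
inverse theorem of its own.

\paragraph{Subtracting the extremal density.}
Much of~\cite{BKM} is spent ensuring that density and correlation survive the
restrictions together. We avoid this with a device from Roth's original
paper~\cite{Roth}: we work with $f=\rho-1_A$, where $\rho$ is the largest density
of a free set in a smaller dimension. For every restriction with enough live
coordinates, the Fourier coefficients of the restricted $f$ are then bounded by
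its mean. This bound is linear in $f$, so it can simply be averaged.

\section{Preliminaries}

If $p=2$, then a free set has at most one point and Theorem~\ref{thm:main} is
trivial. From now on $p$ is odd. Variables under an expectation are independent
and uniform unless we say otherwise, and $x$ always ranges over $\F^n$.

\subsection{The Fourier Decomposition and Box Norms}

For $K\subseteq[n]$, let $\F^K$ be the subspace of vectors in $\F^n$ that vanish
outside $K$. Put $\omega=e^{2\pi\mathrm{i}/p}$. The Fourier coefficients of
$u\colon\F^K\to\mathbb{R}$ are
$\widehat u(\xi)=\E_{y\in\F^K}u(y)\omega^{-\xi\cdot y}$ for $\xi\in\F^K$, and
Parseval's identity reads $\sum_\xi|\widehat u(\xi)|^2=\E[u^2]$.

\begin{definition}
For $f\colon\F^n\to\mathbb{R}$, non-empty $S,T\subseteq\F^n$ and $\xi\in\F^n$,
let
\begin{align*}
\Box_f(S,T)&=\E_{x}\ \E_{s,s'\in S}\ \E_{t,t'\in T}
 f(x+s+t)\,f(x+s'+t)\,f(x+s+t')\,f(x+s'+t'),\\
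w_S(\xi)&=\Big|\E_{s\in S}\omega^{\xi\cdot s}\Big|^2.
\end{align*}
\end{definition}

The quantity $\Box_f(S,T)$ is the fourth power of a Gowers box norm (see, for
example,~\cite{TZ}). It is symmetric in $S$ and $T$.

\begin{fact}\label{fact:positive}
There are numbers $c_{f,T}(\xi)\geq0$, not depending on $S$, such that
\[
\Box_f(S,T)=\sum_{\xi\in\F^n}w_S(\xi)\,c_{f,T}(\xi).
\]
\end{fact}
\begin{proof}
Let $F_{t,t'}(x)=f(x+t)f(x+t')$. By Parseval,
\[
\Box_f(S,T)=\E_{t,t'\in T}\E_x\Big(\E_{s\in S}F_{t,t'}(x+s)\Big)^2
=\sum_\xi w_S(\xi)\E_{t,t'\in T}\big|\widehat{F_{t,t'}}(\xi)\big|^2.\qedhere
\]
\end{proof}

\subsection{Random Restrictions}

For $f\colon\F^n\to\mathbb{R}$, define the restriction
$f_{K,x}\colon\F^K\to\mathbb{R}$ by $f_{K,x}(y)=f(x+y)$. The next fact is the
usual formula for the $U^2$ norm.

\begin{fact}\label{fact:U2}
$\Box_f(\F^K,\F^K)=\E_x\sum_{\xi\in\F^K}|\widehat{f_{K,x}}(\xi)|^4$.
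\end{fact}
\begin{proof}
Fix $x$ and let $u=f_{K,x}$. Substituting $y=s+t$ and $z=s'-s$, the average over
$s,s',t,t'$ becomes $\E_z(\E_y u(y)u(y+z))^2$, where $y,z\in\F^K$. The function
$z\mapsto\E_y u(y)u(y+z)$ has Fourier coefficients $|\widehat u(\xi)|^2$, so
Parseval gives the formula.
\end{proof}

We write $I\sim q$ for a random subset of $[n]$ that contains each coordinate
independently with probability $q$. Note that
\begin{equation}\label{eq:subspace}
w_{\F^I}(\xi)=
\begin{cases}1&\text{if $\xi_i=0$ for all $i\in I$,}\\
0&\text{otherwise.}\end{cases}
\end{equation}

\begin{claim}\label{claim:cube}
For $\lambda\in\{1,2\}$ and all $\xi\in\F^n$, we have
$w_{\{0,\lambda\}^n}(\xi)\leq\E_{I\sim p^{-2}}w_{\F^I}(\xi)$.
\end{claim}
\begin{proof}
Suppose that $\xi$ has $k$ non-zero coordinates. By~\eqref{eq:subspace}, the
right side is $(1-p^{-2})^k$. The left side is
$\prod_i\cos^2(\pi\lambda\xi_i/p)\leq(1-\sin^2(\pi/p))^k$, and
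$\sin(\pi/p)\geq1/p$.
\end{proof}

\subsection{Block Subspaces}

Let $r(m)$ be the largest density of a free subset of $\F^m$. A \emph{block
subspace} of dimension $m$ is the span of the indicator vectors
$1_{B_1},\ldots,1_{B_m}$ of disjoint non-empty sets $B_1,\ldots,B_m\subseteq[n]$.
These are the subspaces behind the specialized changes of basis of~\cite{BKM},
where the following observation is also made.

\begin{claim}\label{claim:block}
If $A\subseteq\F^n$ is free and $V$ is a block subspace of dimension $m$, then
$\E_{v\in V}1_A(z+v)\leq r(m)$ for every $z\in\F^n$. In particular,
$r(n)\leq r(m)$ whenever $m\leq n$.
\end{claim}
\begin{proof}
The linear bijection $M\colon\F^m\to V$ given by $My=\sum_j y_j1_{B_j}$ sends
$\{0,1,2\}^m\setminus\{0\}$ into $\{0,1,2\}^n\setminus\{0\}$. Hence
$\{y\in\F^m: z+My\in A\}$ is free, and has density at most $r(m)$. Averaging over
$z$ gives the second assertion.
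\end{proof}

\section{Density Increment Tools}

For $g,h,f\colon\F^n\to\mathbb{R}$, define
\[
\Lambda(g,h,f)=\E_x\ \E_{a,b\in\{0,1\}^n}g(x)\,h(x+a+b)\,f(x+2a+2b).
\]
We first bound $\Lambda$ by the $U^2$ norms of random restrictions of $f$, and
then bound these norms when $f$ comes from a free set.

\subsection{From Correlations to Random Restrictions}

\begin{lemma}\label{lem:control}
For all $g,h,f\colon\F^n\to[-1,1]$,
\[
\Lambda(g,h,f)^4\leq\E_{K\sim p^{-4}}\Box_f(\F^K,\F^K).
\]
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(g,h,f)$, and let $a,b,b'$ range over $\{0,1\}^n$.
Replacing $x$ by $x-a$ gives
\[
\Lambda=\E_{x,a}\Big[g(x-a)\E_b h(x+b)f(x+a+2b)\Big].
\]
By Cauchy--Schwarz in $(x,a)$,
\[
\Lambda^2\leq\E_{x,a}\Big(\E_b h(x+b)f(x+a+2b)\Big)^2
=\E_{x,b,b'}\Big[h(x+b)h(x+b')\E_a f(x+a+2b)f(x+a+2b')\Big],
\]
and by Cauchy--Schwarz in $(x,b,b')$,
\[
\Lambda^4\leq\E_{x,b,b'}\Big(\E_a f(x+a+2b)f(x+a+2b')\Big)^2
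=\Box_f(\{0,1\}^n,\{0,2\}^n).
\]
Let $I,J\sim p^{-2}$ be independent. Apply Fact~\ref{fact:positive} and
Claim~\ref{claim:cube} to the first argument of $\Box_f$, and then, by symmetry,
to the second:
\[
\Box_f(\{0,1\}^n,\{0,2\}^n)\leq\E_I\Box_f(\F^I,\{0,2\}^n)
\leq\E_{I,J}\Box_f(\F^I,\F^J).
\]
Finally let $K=I\cap J$, so that $K\sim p^{-4}$. By~\eqref{eq:subspace}, both
$w_{\F^I}$ and $w_{\F^J}$ are pointwise at most $w_{\F^K}$. Using
Fact~\ref{fact:positive} in each argument again,
\[
\Box_f(\F^I,\F^J)\leq\Box_f(\F^K,\F^J)\leq\Box_f(\F^K,\F^K).\qedhere
\]
\end{proof}

\subsection{Restrictions of a Free Set}

\begin{lemma}\label{lem:free}
Let $A\subseteq\F^n$ be free, let $m\geq1$, and put $f=r(m)-1_A$. If
$K\subseteq[n]$ has size at least $pm$, then
\[
\Box_f(\F^K,\F^K)\leq r(m)-\mu(A).
\]
\end{lemma}
\begin{proof}
Fix $\xi\in\F^K$. For any $p$ coordinates $i_1,\ldots,i_p$, two of the $p+1$ sums
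$\xi_{i_1}+\cdots+\xi_{i_j}$, $0\leq j\leq p$, are equal. So any $p$ coordinates
contain a non-empty set $B$ with $\sum_{i\in B}\xi_i=0$. As $|K|\geq pm$, we can
find $m$ disjoint such sets in $K$. They define a block subspace
$V\subseteq\F^K$ of dimension $m$ with $\xi\cdot v=0$ for all $v\in V$.

By Claim~\ref{claim:block}, the average of $f$ on every coset of $V$ is
non-negative. Therefore, for every $x$,
\[
|\widehat{f_{K,x}}(\xi)|
=\Big|\E_{y\in\F^K}\omega^{-\xi\cdot y}\E_{v\in V}f(x+y+v)\Big|
\leq\E_{y\in\F^K}\E_{v\in V}f(x+y+v)=\E[f_{K,x}].
\]
The right side does not depend on $\xi$. Since $|f|\leq1$, Parseval gives
$\sum_\xi|\widehat{f_{K,x}}(\xi)|^2\leq1$, and so
\[
\sum_\xi|\widehat{f_{K,x}}(\xi)|^4\leq\max_\xi|\widehat{f_{K,x}}(\xi)|^2
\leq\max_\xi|\widehat{f_{K,x}}(\xi)|\leq\E[f_{K,x}].
\]
Averaging over $x$ and using Fact~\ref{fact:U2}, we get
$\Box_f(\F^K,\F^K)\leq\E[f]=r(m)-\mu(A)$.
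\end{proof}

\section{Proof of the Main Result}

\subsection{The Basic Density Increment}

We state the increment in terms of $r$: dividing the dimension by $p^6$ raises
the extremal density from $\alpha$ to at least $\alpha+\alpha^{12}/81$, up to a
small error.

\begin{lemma}\label{lem:step}
For every integer $m\geq1$,
\[
r(p^6m)^{12}\leq81\Big(r(m)-r(p^6m)+\frac1m\Big).
\]
\end{lemma}
\begin{proof}
Put $n=p^6m$, $\alpha=r(n)$, $\rho=r(m)$ and $\eps=\rho-\alpha+1/m$, and recall
that $\rho\geq\alpha$. Let $A\subseteq\F^n$ be free of density $\alpha$, and let
$f=\rho-1_A$.

For $K\sim p^{-4}$, the size $|K|$ has mean $p^2m$ and variance at most $p^2m$.
By Chebyshev's inequality,
\[
\Pr[|K|<pm]\leq\frac{p^2m}{(p^2m-pm)^2}\leq\frac1m.
\]
We have $\Box_f(\F^K,\F^K)\leq\rho-\alpha$ when $|K|\geq pm$, by
Lemma~\ref{lem:free}, and $\Box_f(\F^K,\F^K)\leq1$ always. Thus
$\E_K\Box_f(\F^K,\F^K)\leq\eps$, and Lemma~\ref{lem:control} with
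$g=(\rho+1_A)/2$ and $h=1_A$ gives
\begin{equation}\label{eq:upper}
\Lambda(\rho+1_A,\,1_A,\,\rho-1_A)\leq2\eps^{1/4}.
\end{equation}
The left side of~\eqref{eq:upper} expands to
\[
\rho^2\alpha+\rho\,\Lambda(1_A,1_A,1)-\rho\,\Lambda(1,1_A,1_A)
-\Lambda(1_A,1_A,1_A).
\]
The two middle terms cancel, by the substitution $x\mapsto x+a+b$. Since $A$ is
free, only $a=b=0$ contributes to the last term, so
$\Lambda(1_A,1_A,1_A)=4^{-n}\alpha\leq m^{-1/4}\leq\eps^{1/4}$. Hence
$\alpha^3\leq\rho^2\alpha\leq3\eps^{1/4}$, and taking fourth powers proves the
lemma.
\end{proof}

\subsection{Iterating the Density Increment}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=\log_p n$. The bound is trivial if $\ell\leq2^{12}$, so assume
otherwise and put $k=\lfloor\ell/6\rfloor\geq\ell/12$. For $0\leq j<k$ we have
$p^{6j+6}\leq n$, and so $r(n)\leq r(p^{6j+6})$. Summing Lemma~\ref{lem:step}
over $m=p^{6j}$ gives a telescoping sum:
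\[
k\,r(n)^{12}\leq81\sum_{j=0}^{k-1}\big(r(p^{6j})-r(p^{6j+6})+p^{-6j}\big)
\leq81(1+2)=243.
\]
Therefore $r(n)^{12}\leq2916/\ell\leq2^{12}/\ell$, as required.
\end{proof}

\begin{remark}\label{rem:binary}
Lemma~\ref{lem:control} is false for differences in $\{0,1\}^n$, because of the
product functions that appear in~\cite{CSP6}. Take a non-constant
$u\colon\F\to\{\pm1\}$, and let $f(x)=\prod_i u(x_i)$, $g(x)=\prod_i u(x_i+1)$
and $h=fg$. Then $g(x)h(x+d)f(x+2d)=1$ for all $x$ and all $d\in\{0,1\}^n$. On
the other hand, $\Box_f(\F^K,\F^K)=\theta^{|K|}$ with
$\theta=\sum_\xi|\widehat u(\xi)|^4<1$, so the right side of the lemma tends to
$0$ as $n\to\infty$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CSP6} A.~Bhangale, S.~Khot, Y.~P.~Liu and D.~Minzer,
\emph{On approximability of satisfiable $k$-CSPs: VI}, arXiv:2411.15133.

\bibitem{Count} A.~Bhangale, S.~Khot, Y.~P.~Liu and D.~Minzer,
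\emph{A counting lemma for somewhat restricted $3$-APs}, arXiv:2608.17365.

\bibitem{BKM} A.~Bhangale, S.~Khot and D.~Minzer,
\emph{Effective bounds for restricted $3$-arithmetic progressions in
$\mathbb{F}_p^n$}, Discrete Analysis 2024:16; arXiv:2308.06600.

\bibitem{CSP4} A.~Bhangale, S.~Khot and D.~Minzer,
\emph{On approximability of satisfiable $k$-CSPs: IV}, STOC 2024.

\bibitem{CFP} D.~Conlon, J.~Fox and H.~T.~Pham,
\emph{A note on arithmetic progressions with restricted differences},
arXiv:2605.13628.

\bibitem{CLP} E.~Croot, V.~F.~Lev and P.~P.~Pach,
\emph{Progression-free sets in $\mathbb{Z}_4^n$ are exponentially small},
Ann. of Math. 185 (2017), 331--337.

\bibitem{EG} J.~S.~Ellenberg and D.~Gijswijt,
\emph{On large subsets of $\mathbb{F}_q^n$ with no three-term arithmetic
progression}, Ann. of Math. 185 (2017), 339--343.

\bibitem{FK} H.~Furstenberg and Y.~Katznelson,
\emph{A density version of the Hales--Jewett theorem},
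J. Anal. Math. 57 (1991), 64--119.

\bibitem{Gow} W.~T.~Gowers, \emph{A new proof of Szemer\'edi's theorem},
Geom. Funct. Anal. 11 (2001), 465--588.

\bibitem{Green} B.~Green, \emph{100 open problems}, manuscript.

\bibitem{HHM} J.~H\k{a}z{\l}a, T.~Holenstein and E.~Mossel,
\emph{Product space models of correlation: between noise stability and additive
combinatorics}, Discrete Analysis 2018:20.

\bibitem{KM} Z.~Kelley and R.~Meka, \emph{Strong bounds for $3$-progressions},
FOCS 2023.

\bibitem{Mes} R.~Meshulam, \emph{On subsets of finite abelian groups with no
$3$-term arithmetic progressions}, J. Combin. Theory Ser. A 71 (1995), 168--172.

\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions},
Cambridge University Press, 2014.

\bibitem{Poly} D.~H.~J.~Polymath, \emph{A new proof of the density Hales--Jewett
theorem}, Ann. of Math. 175 (2012), 1283--1327.

\bibitem{Roth} K.~F.~Roth, \emph{On certain sets of integers},
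J. London Math. Soc. 28 (1953), 104--109.

\bibitem{Sze} E.~Szemer\'edi, \emph{On sets of integers containing no $k$
elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.

\bibitem{TZ} T.~Tao and T.~Ziegler, \emph{Polynomial patterns in the primes},
arXiv:1603.07817.

\end{thebibliography}
\end{document}
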